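\documentclass[11pt]{amsart}
\usepackage{hyperref}
\usepackage{microtype}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\defi}[1]{\textbf{#1}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\val}{val}

\title{Embeddings of tropical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
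We prove a tropical Kodaira embedding theorem: a closed tropical manifold of any dimension has a modification which is a smooth tropical variety in Euclidean space if and only if it carries a positive line bundle. The main step is a Bertini theorem, which gives smooth transverse divisors in the presence of arbitrary matroidal singularities. By lifting these divisors, we construct smooth tropicalizations for a class of higher-dimensional analogues of Mumford curves, which includes the varieties uniformized by Drinfeld's space.
\end{abstract}

\maketitle

\section{Introduction}

A smooth tropical variety can be given abstractly, by gluing Bergman fans of matroids, or concretely, as a polyhedral complex in Euclidean space. Cartwright, Dudzik, Manjunath, and Yao showed that for curves the two descriptions agree: after tropical modification, every abstract tropical curve is a smooth curve in some $\RR^d$~\cite[Thm.~1.1]{cdmy}. We determine when this happens in higher dimensions. A tropical manifold will be called closed if it is compact, connected, and has no points at infinity. As for curves, an embedding of~$X$ is an isomorphism from a modification of~$X$ onto a smooth tropical variety.

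\begin{thm}\label{thm:kodaira}
A closed tropical manifold has an embedding in some $\RR^d$ if and only if it has a positive line bundle.
\end{thm}

The condition is automatic for curves, but it fails for most real tori of dimension at least two. For tori, Kawaguchi and Yamaki proved that positivity is equivalent to the existence of a faithful piecewise linear map to tropical projective space~\cite{ky}. The image of such a map is not balanced, and the difficulty in Theorem~\ref{thm:kodaira} is to complete it to a variety which is \emph{smooth}. On a curve one attaches rays at general points. In higher dimensions one must modify along divisors, and general tropical divisors are neither smooth nor transverse. Our main step is therefore a Bertini theorem.

\begin{thm}\label{thm:bertini}
Let $L$ be a positive line bundle on a closed tropical manifold~$X$. Then some positive multiple of~$L$ has a section whose divisor is a nonempty tropical manifold, with all weights equal to one, which is transverse to the singular strata of~$X$.
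\end{thm}

No realizability or rationality is assumed. For hypersurfaces in~$\RR^n$, the corresponding statement is the theorem of Knudsen, Mumford, and Waterman on unimodular triangulations of dilated polytopes~\cite[Ch.~III]{kkms}. On a singular space, a triangulation which repairs a divisor on one stratum can damage it on the others. We separate the strata by adding translates of the canonical divisor, whose local Newton polytopes are matroid polytopes.

Our divisors lift to algebraic ones. Jell proved that a curve of positive genus has a smooth tropicalization exactly when it is a Mumford curve~\cite{jell}. In higher dimensions, faithful tropicalizations of skeleta were constructed by Gubler, Rabinoff, and Werner~\cite{grw}, following~\cite{bpr}, and were refined by Amini, Piquerez, and Wu~\cite{apw}. These results do not make the whole tropicalization smooth, which is the hypothesis under which tropical homology computes Hodge numbers~\cite{ikmz}. We say that a variety~$V$ has a linear atlas over~$X$ if $V^\an$ maps to~$X$, and this map is locally the tropicalization of the complement of a hyperplane arrangement (Definition~\ref{def:atlas}). Mumford curves are the one-dimensional examples.

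\begin{thm}\label{thm:realization}
Let $V$ be a smooth projective variety over a complete discretely valued field. Suppose that $V$ has a linear atlas over a closed tropical manifold~$X$ and an ample line bundle whose tropicalization is positive. Then, after a finite extension of the field, a dense open subset of~$V$ has a closed embedding in $\Gm^d$ whose tropicalization is smooth, has all weights equal to one, and is isomorphic to a modification of~$X$.
\end{thm}

\begin{cor}\label{cor:drinfeld}
Let $F$ be a non-archimedean local field and let $\Gamma \subset \mathrm{PGL}_{n+1}(F)$ be discrete, cocompact, and torsion-free. Then the conclusion of Theorem~\ref{thm:realization} holds for the quotient of Drinfeld's space by~$\Gamma$, with $X$ the quotient of the Bruhat--Tits building.
\end{cor}

\noindent For instance, this applies to Mumford's fake projective plane~\cite{mumford}. In contrast with the case of curves in~\cite{cdmy}, we obtain no bound on~$d$, and we do not treat manifolds with points at infinity.

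Section~\ref{sec:manifolds} contains the definitions and the easy half of Theorem~\ref{thm:kodaira}. Section~\ref{sec:triangulations} constructs the triangulations that we need. We prove Theorem~\ref{thm:bertini} in Section~\ref{sec:bertini}, Theorem~\ref{thm:kodaira} in Section~\ref{sec:embeddings}, and the algebraic statements in Section~\ref{sec:realizations}.

\section{Tropical manifolds and their modifications}\label{sec:manifolds}

Let $M$ be a simple matroid on a set~$E$, and write $w(B) = \sum_{i \in B} w_i$ for a basis~$B$. The \defi{Bergman fan} $\cB(M) \subset \RR^E/\RR(1,\dots,1)$ consists of those~$w$ for which every element lies in a basis maximizing $w(B)$. We use the following standard facts; see~\cite{ak,fs}. The set $\cB(M)$ is a union of normal cones of the matroid polytope. It is subdivided by the cones spanned by the indicator vectors~$e_F$ of chains of flats. Near each point it is a product of a vector space and the Bergman fans of the components of the matroid of maximizing bases. A product of Bergman fans is the Bergman fan of a parallel connection. Finally, the edges of the matroid polytope are \defi{roots} $w_i - w_j$. Linearly independent roots form a forest, and so they are part of a lattice basis.

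\begin{defn}
A \defi{tropical manifold} is a Hausdorff space with a sheaf of integral affine functions, locally isomorphic to an open subset of a Bergman fan~\cite{mz14}. It is \defi{closed} if it is compact and connected. A \defi{chart} at~$x$ identifies a neighborhood of~$x$ with a star-shaped neighborhood of the origin in some $\cB(M)$. A \defi{line bundle} is a torsor under the sheaf of integral affine functions.
\end{defn}

We write line bundles additively. Affine functions may have real slopes unless they are called integral, and their constant terms are always arbitrary. An affine function on a chart extends uniquely to the ambient vector space. From now on, $X$ is a closed tropical manifold of dimension $n \geq 1$, with a fixed metric.

\begin{defn}\label{def:positive}
A line bundle~$L$ is \defi{positive} if it has a continuous section~$\phi$ and there is an $\epsilon_0>0$ with the following property. For each $y \in X$, there is an affine section~$a_y$ on the $\epsilon_0$-ball about~$y$ such that $a_y(y) = \phi(y)$ and $a_y < \phi$ on the rest of the ball.
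\end{defn}

This is a uniform version of the strict local convexity used to define K\"ahler forms in~\cite{apw}.

\begin{ex}
Closed tropical manifolds of dimension one are metric graphs without leaves, and they always have positive line bundles. On a torus $\RR^n/\Pi$, a positive line bundle exists exactly when there is a positive definite form which pairs $\Pi$ integrally with~$\ZZ^n$; see~\cite{mz08}. For $n \geq 2$, this fails for general~$\Pi$.
\end{ex}

In a chart, fix a basis $B_0$ and put $\kappa(w) = \max_B \big(w(B) - w(B_0)\big)$. We call the functions in this maximum the monomials of~$\kappa$.

\begin{lem}\label{lem:canonical}
The functions~$\kappa$ of two charts differ by an integral affine function on the overlap. They therefore define a section~$\kappa$ of a line bundle~$K$.
\end{lem}

\begin{proof}
Suppose that $f$ is linear on the cones of chains of flats. Consider a chain which is maximal except for a gap $G \subset H$ of length two. The weight of the divisor of~$f$ on its cone is
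\begin{equation}\label{eq:weight}
\sum_{G \subsetneq F \subsetneq H} \big(f(e_F) - f(e_G)\big) - \big(f(e_H) - f(e_G)\big).
\end{equation}
Up to a linear function, $\kappa(e_F)$ is the rank of~$F$. So the weight of~$\kappa$ is $k-2$, where $k$ is the number of sheets of~$X$ meeting along the cone, and this does not depend on the chart.

Thus, in a small chart at any point of the overlap, the difference~$f$ has zero divisor. In particular, it is linear on each cone, once we subtract its value at the origin. Subtract also the integral linear function on~$\RR^E$ which agrees with~$f$ on the vectors~$e_i$. The vanishing of~\eqref{eq:weight} shows, by induction on the rank, that the result is zero on every~$e_F$.
\end{proof}

For a point~$y$ in a chart, let $P_y$ be the face of the matroid polytope maximizing~$y$, and let $\Lambda_y$ be the common kernel of its edges. This is the largest subspace along which, near~$y$, the space~$X$ is invariant and $\kappa$ is affine, so it does not depend on the chart. It is the tangent space of the stratum through~$y$.

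\begin{defn}\label{def:transverse}
A \defi{convex section} of a line bundle is one which is locally a maximum of finitely many integral affine sections. Its \defi{divisor} is the locus where it is not affine. A family $\psi_1, \dots, \psi_t$ of convex sections is \defi{transverse} at~$y$ if, near~$y$, we can write $\psi_i = \max(a_{i0}, \dots, a_{ir_i})$, with $a_{ij}(y) = \psi_i(y)$, so that the slopes of all the differences $a_{ij} - a_{i0}$, for $j \geq 1$, restrict to part of a basis of the integral linear functions on~$\Lambda_y$.
\end{defn}

We abbreviate the last condition by saying that the differences are \defi{unimodular} on~$\Lambda_y$. At most $n$ members of a transverse family fail to be affine at any one point.

\begin{defn}
The \defi{modification} $X'$ of~$X$ along $\psi_1, \dots, \psi_t$ is the set of points $(x, y_1, \dots, y_t)$ in the sum of the line bundles such that $y_i \leq \psi_i(x)$, with equality unless $x$ lies on the divisor of~$\psi_i$. Its integral affine functions are generated locally by those of~$X$ and by the~$y_i$. An \defi{embedding} of~$X$ is a proper injective integral affine map $h \colon X' \to \RR^d$, for the modification along some transverse family, such that every germ of an integral affine function on~$X'$ is pulled back from~$\RR^d$.
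\end{defn}

For a transverse family, the differences in Definition~\ref{def:transverse} are coordinates which identify $X$ locally with $\RR^{r_1} \times \dots \times \RR^{r_t} \times Y$, for a Bergman fan~$Y$. The modification replaces each $\RR^{r_i}$ by the standard tropical hyperplane in $\RR^{r_i+1}$. Hence the divisors are tropical manifolds with weights one, and $X'$ is a tropical manifold obtained by $t$ elementary modifications in the sense of~\cite{mikhalkin}. The image of an embedding is locally a Bergman fan, up to translation and $\mathrm{GL}_d(\ZZ)$. In other words, it is a smooth tropical variety.

\begin{prop}\label{prop:converse}
If $X$ has an embedding, then it has a positive line bundle.
\end{prop}

\begin{proof}
Put $\gamma(x) = h(x, \psi_1(x), \dots, \psi_t(x))$ and $\phi = \lVert\gamma\rVert^2 + C\sum \psi_i$, for a large integer~$C$. By compactness, there is an $\epsilon_0$ such that, on each $\epsilon_0$-ball, every $\psi_i$ is a finite maximum of affine sections and $\gamma$ is an affine map plus $\sum v_i \psi_i$, with uniformly bounded vectors~$v_i$. Since $\gamma$ is injective, for $x \neq y$ we have
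\[
\phi(x) > 2\gamma(y)\cdot\gamma(x) - \lVert\gamma(y)\rVert^2 + C\sum\psi_i(x),
\]
and equality holds at $x = y$. On the ball about~$y$, the right side is an affine section plus a nonnegative combination of the~$\psi_i$. Replacing each~$\psi_i$ by an affine minorant which touches it at~$y$ gives~$a_y$.
\end{proof}

\section{Unimodular triangulations}\label{sec:triangulations}

We need the theorem of Knudsen, Mumford, and Waterman with two coprime dilation factors. Liu proved that all large dilations have unimodular triangulations, extending methods of Adiprasito, Liu, and Temkin~\cite{liu,alt}. He remarks that the triangulations can be made regular, but does not include a proof. We therefore prove the special case that we use. The reduction of volumes by box points follows~\cite{kkms} and~\cite{hpps}, and the freedom in the dilation factor is an idea from~\cite{alt,liu}.

A \defi{lattice complex} is a finite simplicial complex~$\cK$ with, for each simplex~$\sigma$, a group $\ZZ^\sigma \subset \Xi_\sigma \subset \QQ^\sigma$. We require that the \defi{index} $[\Xi_\sigma : \ZZ^\sigma]$ is finite, that coordinate sums on $\Xi_\sigma$ are integers, and that $\Xi_{\sigma'} = \Xi_\sigma \cap \QQ^{\sigma'}$ for each face~$\sigma'$. The dilate $c\sigma$ is the set of nonnegative vectors in $\RR^\sigma$ with sum~$c$, and its lattice points are those in~$\Xi_\sigma$. A \defi{box point} is a nonzero $p \in \Xi_\sigma$ with all coordinates in $[0,1)$.

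A triangulation of $c\cK$ with lattice vertices is again a lattice complex. It is \defi{unimodular} if all indices are one, and \defi{regular} if a single height function induces it, by lower convex hulls, on every~$c\sigma$. A regular triangulation of a dilate of a regular triangulation is regular.

\begin{prop}\label{prop:kmw}
If $\cK$ has dimension at most~$n$ and $c > 2n$ is an integer, then $c^N\cK$ has a regular unimodular triangulation for all large~$N$.
\end{prop}

\begin{lem}\label{lem:reduce}
Suppose that we have marked some box points, so that each simplex contains the support of at most one of them. Then $c\cK$ has a regular triangulation with the following properties, for every~$\sigma$.
\begin{enumerate}
\item The simplices in $c\sigma$ have index at most that of~$\sigma$. The inequality is strict if $\sigma$ contains a marked support.
\item For each simplex in $c\sigma$, the vertices which lie on faces containing no marked support are part of an affine basis of $\ZZ^\sigma \cap \{\sum x_i = c\}$.
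\end{enumerate}
\end{lem}

\begin{proof}
For each marked~$p$, choose $o \in \supp p$ and let $h \leq n$ be the sum of its coordinates. If $\sigma \supset \supp p$, we use three sets of lattice points. The set $A_0$ consists of the $x \in c\sigma \cap \ZZ^\sigma$ with $x_i = 0$ for some $i \in \supp p$. For $k = 1,2$, we put $A_k = c\sigma \cap (kp + \ZZ^\sigma_{\geq 0})$. If $\sigma$ contains no marked support, we use only $A_0 = c\sigma \cap \ZZ^\sigma$. These choices agree on faces. On~$A_k$, we write $x = kp + z$.

Our heights are $w_1 + \epsilon w_2 + \epsilon^2 w_3 + \epsilon^3 w_4$, for small~$\epsilon$. The first three functions vanish on~$A_0$. On $A_1 \cup A_2$, the function~$w_1$ is $-1$, and $w_2$ is a convex piecewise linear function of $x_o - p_o$ with breaks at $1, \dots, c-2h$. The function~$w_3$ is $0$ on~$A_1$ and $-1$ on~$A_2$. Finally, $w_4 = \sum z_i^2 + \ell_k(z)$ on~$A_k$, where $\ell_0 = 0$ and $\ell_1, \ell_2$ are generic linear functions. We then refine by pulling the vertices in one fixed order.

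Suppose that $\sigma \supset \supp p$. The lower hull of~$w_1$ is $-\min(1, \min_{i \in \supp p} x_i/p_i)$. Its cells are the simplex $S = \{x \geq p\}$ and, for each $i \in \supp p$, the convex hull of the facets $x_i = 0$ of~$c\sigma$ and $x_i = p_i$ of~$S$. Put $x' = x - p$. The function~$w_2$ cuts $S$ into slabs $k \leq x_o' \leq k+1$ and a tip $x'_o \geq c-2h$. In each piece, the points of~$A_2$ span the simplex on which $x'_o = k + p_o$ and $x'_i \geq p_i$ for $i \neq o$. In the tip, $k = c-2h$ and this simplex is a point. Minkowski interpolation between the piece and this simplex interpolates their defining inequalities. Hence the lower hull of~$w_3$ is the negative of the minimum of
\[
\frac{x'_o - k}{p_o}, \qquad \frac{k+1-x'_o}{1-p_o}, \qquad \frac{x'_i}{p_i} \quad (i \in \supp p,\ i \neq o),
\]
with the second function omitted in the tip. Thus, in every maximal cell obtained so far, the points lie on two hyperplanes $x_i = \mathrm{const}$ at a distance $\theta<1$. One hyperplane carries points of some~$A_k$ and the other carries points of~$A_{k+1}$.

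Now include~$w_4$. On each~$A_k$, the height is a sum of strictly convex functions of the individual~$z_i$. The points of a cell in~$A_k$ minimize such a sum subject to $\sum z_i$ being fixed, so they are the vertices of a translated hypersimplex. The direction space of this hypersimplex consists of the vectors of sum zero supported on some set of coordinates. Since $\ell_1$ and $\ell_2$ are generic, the two hypersimplices of a cell have no direction $e_i - e_j$ in common. So their direction spaces are independent, their lattices together generate the lattice of the hyperplane, and the cell is their join.

Pulling triangulations of hypersimplices are unimodular, since all their facets have lattice width one~\cite[Sec.~2]{hpps}. Each maximal simplex in~$c\sigma$ therefore has $\theta$ times the index of~$\sigma$, and its vertices in~$A_0$ are part of an affine basis. If $\sigma$ contains no marked support, then the cells are single hypersimplices and the index is unchanged.
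\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kmw}]
Lemma~\ref{lem:reduce} with no marked points preserves unimodularity. So it suffices to lower the largest index $I>1$. We construct regular triangulations $T_k$ of $c^k\cK$ and subcomplexes $\cK_k \subset \cK$, starting with $T_0 = \cK_0 = \cK$, such that:
\begin{itemize}
\item[(i)] all indices in~$T_k$ are at most~$I$, and the simplices of index~$I$ lie in $c^k\cK_k$;
\item[(ii)] for each simplex $\tau \subset c^k\sigma$ of~$T_k$, its vertices in $c^k\cK_k$ are part of an affine basis of $\ZZ^\sigma \cap \{\sum x_i = c^k\}$.
\end{itemize}
If $\tau$ lies in $c^k\cK_k$, then (ii) shows that $\lambda \mapsto \sum \lambda_v v$ embeds $\Xi_\tau/\ZZ^\tau$ in $\Xi_\sigma/\ZZ^\sigma$. So we are finished when $\cK_k$ has no simplex of index~$I$.

Otherwise, take a box point~$p$ of such a simplex, and form $\cK_{k+1}$ by deleting the simplices containing $\supp p$. Mark the box points~$\lambda$ of simplices of~$T_k$ in $c^k\cK_k$ for which $\sum \lambda_v v - p$ is an integer vector. By~(ii), no simplex contains two marked supports, so Lemma~\ref{lem:reduce} defines~$T_{k+1}$. If $\tau$ has index~$I$, then the embedding above is bijective. Hence $\tau$ either contains a marked support or lies in $c^k\cK_{k+1}$, which gives~(i). No marked support lies in $c^k\cK_{k+1}$, so part~(2) of the lemma gives~(ii). The complexes $\cK_k$ decrease, and so the process stops.
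\end{proof}

\section{Transverse sections}\label{sec:bertini}

Fix a positive line bundle~$L$, with $\phi$ and $\epsilon_0$ as in Definition~\ref{def:positive}. Choose a finite cover~$\cU$ by charts of diameter less than~$\epsilon_0$, on which $L$ and~$K$ are trivial. Let $m$ be the largest number of monomials of~$\kappa$ in these charts. Choose $s>0$ so that each set of diameter at most~$4s$ lies in a member of~$\cU$. Then choose $0<r<s/4$ so that each set of diameter at most~$4r$ lies in one of finitely many \defi{small charts}, of diameter less than~$s/2$.

\begin{defn}\label{def:polynomial}
A \defi{polynomial} is a convex section presented as
\[
\psi(x) = \max\{a(x) \mid x \in \Omega_a\},
\]
where $a$ runs over finitely many local integral affine sections, called \defi{monomials}, and the sets $\Omega_a$ are compact. A monomial is \defi{active} on its \defi{contact set} $D_a = \{x \in \Omega_a \mid a(x) = \psi(x)\}$. We require that $D_a$ has diameter less than~$r$, that its closed $r$-neighborhood lies in the interior of~$\Omega_a$, and that $a$ is defined on its closed $s$-neighborhood.
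\end{defn}

We discard monomials which are never active. By shrinking~$\Omega_a$, we may assume that it lies in a small chart. Every monomial, of any polynomial, which is active somewhere in~$\Omega_a$ is affine on that whole chart. When monomials are added, their sets~$\Omega_a$ are intersected. For polynomials, transversality refers to all of the active monomials.

We will repeatedly use one compactness argument. Say that an affine section~$b$ \defi{supports} a convex section~$\Phi$ if $b \leq \Phi$ on~$\Omega_b$ and its contact set is empty or satisfies the conditions above. Take finitely many supporting sections whose contact sets cover~$X$, and add small constants to them. We call the maximum a \defi{perturbation} of~$\Phi$. A \defi{standard neighborhood} $O_x$ is a chart at~$x$ so small that, for the sections under discussion, only the monomials active at~$x$ are active on its closure, and it meets only those~$\Omega_a$ which contain~$x$.
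\begin{itemize}
\item[(P)] Any compact set is covered by finitely many standard neighborhoods of its own points. If the constants are small enough, then every section which is active in the perturbation at a point of~$O_x$ was in contact with~$\Phi$ at~$x$.
\end{itemize}
In particular, the new contact sets lie close to the old ones, and a perturbation with integral slopes is a polynomial. If $\Phi$ is affine along a subspace near a compact set, then so is the perturbation, with the same slope. A \defi{near copy} of a polynomial is obtained by slightly changing the constants of its monomials. Transversality on a compact set passes to near copies.

\begin{lem}\label{lem:initial}
Each $x \in X$ has an open neighborhood $R'_x$, contained in some $U \in \cU$, with the following property. For any integer~$q$ and any integral affine function~$l$ on~$U$, and for all large~$k$, the bundle $kL - qK$ has two polynomials whose only active monomials on~$R'_x$ are $a$ and $a+l$, respectively. The bundles $kL-qK$ also have polynomials with arbitrarily small contact sets.
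\end{lem}

\begin{proof}
For each~$y$, let $\Omega_y$ be the closed $2r$-ball about~$y$. The section~$a_y$ is affine on a member of~$\cU$ containing the closed $2s$-ball. Choose $\delta_y>0$ so that $a_y + \delta_y < \phi$ at all points of~$\Omega_y$ at distance at least $r/3$ from~$y$. We may assume that $\delta_y < \delta_x/4$ for $y \neq x$. Finitely many of the sets where $a_y + \delta_y > \phi$ cover~$X$, and we include the one for~$x$. Let $R'_x \subset \Omega_x$ be the set where $a_x + \delta_x/2 > \phi$.

Add a fixed local affine section of $-qK$ to $k(a_y + \delta_y)$, and round the slope to an integral one. These changes, and the addition of~$l$, are bounded independently of~$k$. So they preserve all the strict inequalities when $k$ is large. Taking all the $\delta_y$ smaller gives the last assertion.
\end{proof}

\begin{lem}\label{lem:copies}
Consider a finite family of polynomials. Suppose that at each~$y$ there are sets $\sigma_1, \dots, \sigma_q$ of integral affine germs, whose internal differences from chosen base elements are jointly unimodular on~$\Lambda_y$. Suppose also that the active monomials of each polynomial are, up to constants, distinct elements of one~$\sigma_k$. Then generic near copies of the polynomials form a transverse family.
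\end{lem}

\begin{proof}
At a point near~$y$, choose a spanning tree on the active monomials of each near copy, and regard it as a graph on the corresponding~$\sigma_k$. A cycle in the union of these graphs would give a nontrivial linear relation among the constants. So the union is a forest, whose edges are unimodular on~$\Lambda_y$, and hence at nearby points.
\end{proof}

In particular, we can add near copies of its members to a transverse family. For any monomial~$b$, we can add a \defi{raised copy}, in which $b$ has the largest added constant. It is then the only active monomial near~$D_b$.

Now fix a transverse family $\cF = (\psi_1, \dots, \psi_t)$ of polynomials, possibly empty. Let $\Lambda_y(\cF) \subset \Lambda_y$ be the subspace on which, for each~$i$, the monomials of~$\psi_i$ active at~$y$ have equal slopes. In a small chart, put $A_y = y + \Lambda_y(\cF)$. The differences of the monomials of~$\kappa$ active at~$y$, together with those of each~$\psi_i$, generate the integral affine functions vanishing on~$A_y$. We have $\Lambda_x(\cF) \subset \Lambda_y(\cF)$ for $y \in O_x$. The sets
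\[
X_j = \{y \mid \dim \Lambda_y(\cF) \leq j\}
\]
are closed, and $X_j$ agrees with~$A_y$ near any $y \in X_j \setminus X_{j-1}$. A polynomial is \defi{transverse to} $\cF$ at~$y$ if the differences of its active monomials are unimodular on $\Lambda_y(\cF)$. Equivalently, adding it to~$\cF$ gives a family which is transverse at~$y$.

There are only finitely many subspaces~$A_y$. Hence, for a generic near copy of any polynomial, the monomials active at each~$y$ have affinely independent slopes along $\Lambda_y(\cF)$. We call such a polynomial \defi{generic}.

Let $m_i$ be the number of monomials of~$\psi_i$, and put
\[
\rho = m\kappa + \sum m_i\psi_i.
\]
The following is the precise form of Theorem~\ref{thm:bertini}.

\begin{thm}\label{thm:precise}
Let $f$ be a polynomial and let $c>2n$ be an integer. For some~$N$, the line bundle of $c^N(f+n\rho)$ has a polynomial~$\psi$ which is everywhere transverse to~$\cF$. We can also arrange the following.
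\begin{enumerate}
\item Each contact set of~$\psi$ lies in an arbitrarily small neighborhood of a contact set of~$f$, and likewise of a contact set of each~$\psi_i$.
\item Given finitely many compact sets $C_x \subset O_x$, with $f$ affine on~$O_x$, the polynomial~$\psi$ is affine along $\Lambda_x(\cF)$ near~$C_x$, with the same slope as $c^N(f + n\rho)$.
\end{enumerate}
\end{thm}

We will make~$f$ transverse along $X_0, X_1, \dots, X_n$ in turn, using one copy of~$\rho$ at each step to keep the strata apart. A \defi{shift} of~$\kappa$ is a translate $\kappa(w-v)$ in a chart of~$\cU$, which we consider only on a fixed compact subset. A \defi{shift} of~$\psi_i$ is a near copy in which the added constants are distinct. In both cases, the monomials change only by constants. A shift \defi{favors} the monomial which receives the largest constant. That monomial is the only active one wherever it was active before. There are generic, arbitrarily small shifts favoring any given monomial.

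\begin{lem}\label{lem:shifts}
Choose shifts $\theta_1, \theta_2, \dots, \theta_T$ in order, each generic and sufficiently small. For a point~$y$, let $w_k$ be a real combination, with coefficient sum zero, of monomials of~$\theta_k$ active at~$y$. If $\sum w_k$ has integral slope along $\Lambda_y(\cF)$, then each $w_k$ is integral on its whole domain.
\end{lem}

\begin{proof}
We use induction on~$T$. Cover $X$ by standard neighborhoods for $\kappa$, $\cF$, and $\theta_1, \dots, \theta_{T-1}$, and take $\theta_T$ small enough for~(P). Let $y \in O_x$. The function~$w_T$ is constant along $\Lambda_x(\cF) \subset \Lambda_y(\cF)$. By induction, applied at~$x$, the other~$w_k$ are integral. So $w_T$ is integral along $\Lambda_y(\cF)$.

Suppose that $\theta_T$ is a shift of~$\psi_i$. Its constants are distinct, so at most one of its active monomials at~$y$ is also active in~$\psi_i$. Thus spanning trees on the active monomials of~$\theta_T$ and of the members of~$\cF$ at~$y$ form a forest on the monomials active at~$x$. This forest is unimodular on~$\Lambda_x$, so $w_T$ has integer coefficients.

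Suppose that $\theta_T = \kappa(w-v)$. Then $w_T$ is constant along~$\Lambda_x$, where the differences coming from~$\cF$ are unimodular. It follows that $w_T$ is integral along all of~$\Lambda_y$. The monomials of~$\theta_T$ active at~$y$ span a face~$Q$ of the matroid polytope. A linear function parallel to both $Q$ and~$P_y$ vanishes at $y-v$ and at~$y$. As $v$ is generic, the directions of the two faces are independent. Bases of these directions consisting of roots are therefore jointly part of a lattice basis. Since $\Lambda_y$ is the kernel of the directions of~$P_y$, we conclude that $w_T$ is integral.
\end{proof}

\begin{prop}\label{prop:step}
Let $1 \leq j \leq n+1$, let $f$ be a polynomial transverse to~$\cF$ along~$X_{j-1}$, and let $\rho'$ be a positive integer multiple of~$\rho$. For some~$N$, there is a polynomial~$f'$ which is transverse to~$\cF$ along~$X_j$, such that $c^{-N}f'$ is an arbitrarily small perturbation of $f+\rho'$.
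\end{prop}

\begin{proof}
\emph{Separating the strata.} For each monomial~$a$ of~$f$, choose a chart of~$\cU$ containing the closed $s$-neighborhood of~$D_a$. Let $\rho_a$ be a sum of shifts, one for each summand $\kappa$ or~$\psi_i$ of~$\rho'$. We arrange that each monomial of~$\kappa$ in this chart, and each monomial of each~$\psi_i$, is favored by one of them. Choose all the shifts, for all~$a$, as in Lemma~\ref{lem:shifts}, and put
\[
g = \max_a\, (a + \rho_a).
\]
A monomial of~$g$ has the form $\mu = a + \sum b_k$. We call $a$ its \defi{head} and the~$b_k$ its \defi{terms}. Removing the added constants gives a section~$\mu^0$ which supports $f+\rho'$.

Cover $X_{j-1}$ by standard neighborhoods of its points, and let $W$ be an open neighborhood of~$X_{j-1}$ whose closure lies in their union. We claim the following, when the shifts are small.
\begin{itemize}
\item[(a)] Let $w = \sum \lambda_\mu\mu$, with $\sum\lambda_\mu = 0$, be a real combination of monomials active at $y \in \overline W$. If $w$ is integral along $\Lambda_y(\cF)$, then it is integral on its whole domain.
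\item[(b)] If $\mu$ is active at $y \in X_j \setminus W$, then, up to constants and repetition, its terms are exactly the monomials of $\kappa$ and the~$\psi_i$ active at~$y$. If $\mu$ is also active at $z \in X_j$, then $A_z = A_y$.
\end{itemize}

For~(a), let $y \in O_x$ with $x \in X_{j-1}$. Let $\lambda_a$ be the total coefficient of the monomials with head~$a$, and pick one of them,~$\mu_a$. Then $w = \sum \lambda_a\mu_a + \sum w_k$, where the $w_k$ are as in Lemma~\ref{lem:shifts}. Along $\Lambda_x(\cF)$, the $w_k$ are constant, and every $\mu_a - a$ has the slope of~$\rho'$. So $\sum\lambda_a a$ is integral there. Since $f$ is transverse at~$x$, the $\lambda_a$ are integers. Lemma~\ref{lem:shifts} now shows that the $w_k$ are integral, which proves~(a).

For~(b), property~(P) on the compact set $X_j \setminus W$ shows that every term of~$\mu$ is active at~$y$ before shifting. Conversely, if $\mu$ is active at any point~$z$, then each monomial of $\kappa$ or~$\psi_i$ active at~$z$ is a term of~$\mu$, because some shift favors it. Taking $z=y$ gives the first assertion. In general we get $A_z \supset A_y$, and for $z \in X_j$ these have the same dimension.

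By~(P), both properties pass to near copies, and we replace~$g$ by a generic one.

\emph{The dual complex.} Let $\cK$ consist of the sets of monomials of~$g$ which are simultaneously active at some point of~$X_j$. If $\sigma$ is active at $y \in X_j$, put
\[
\Xi_\sigma = \Big\{\lambda \in \QQ^\sigma \Bigm| \textstyle\sum \lambda_\mu \in \ZZ \text{ and } \sum\lambda_\mu\mu \text{ is integral along } \Lambda_y(\cF)\Big\}.
\]
This does not depend on~$y$. Indeed, if all the possible points~$y$ lie in~$W$, this follows from~(a), and otherwise it follows from~(b). Since $g$ is generic, $\cK$ is a lattice complex of dimension at most~$n$. Proposition~\ref{prop:kmw} gives heights $\eta(z)$ on the lattice points of $c^N\cK$ which induce a unimodular triangulation.

We must turn these lattice points into integral monomials on~$X$. Let $p$ be a box point. If $\supp p$ is active at a point of $W \cap X_j$, then $\sum p_\mu\mu$ is integral by~(a), and we put $d_p = 0$. Otherwise, $\supp p$ is active at some $y \in X_j \setminus W$. On a chart of~$\cU$ containing the closed $2s$-ball about~$y$, choose an integral affine section which agrees with $\sum p_\mu\mu$ on~$A_y$. Write it as $\sum p_\mu\mu + d_p$, so that $d_p$ vanishes on~$A_y$. Also put $d_0 = 0$. For a lattice point~$z$ with fractional part~$p$, the section
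\[
b_z = \sum z_\mu\mu + d_p
\]
is integral. Let $b_z^0 = \sum z_\mu\mu^0 + d_p$.

\emph{Controlling the corrections.} Let $Z$ be the intersection of the contact sets of the~$\mu^0$, for $\mu \in \supp z$. We claim that, for large~$N$, the section $c^{-N}b_z^0$ supports $f+\rho'$ with contact set~$Z$, and that $d_p$ vanishes on~$X_j$ near~$Z$.

This is clear when $d_p=0$. Otherwise, all the monomials $\mu \in \supp z$ are active at a point $y \in X_j\setminus W$, and $d_p$ vanishes on~$A_y$. If $b$ and~$b'$ are unshifted terms of~$\mu$ which both belong to~$\kappa$, or both to the same~$\psi_i$, then $\lvert b-b'\rvert \leq f+\rho'-\mu^0$. By~(b), such differences cut out~$A_y$. Hence
\[
\lvert d_p\rvert \leq C\,(f+\rho'-\mu^0)
\]
on the common part of the sets~$\Omega_\mu$, with $C$ independent of~$N$. Averaging with the weights $c^{-N}z_\mu$ proves the first assertion, once $c^N>C$.

Next, let $x \in Z$. Then $x \in A_y$ and $\Lambda_x(\cF) \subset \Lambda_y(\cF)$, and the heads of the monomials in $\supp p$ are active at~$x$. Along~$A_y$, the differences of these monomials have the same slopes as the differences of their heads. If $x$ were in~$X_{j-1}$, then transversality of~$f$ would give $\supp p$ index one, which is impossible. So $Z \subset A_y \setminus X_{j-1}$, and $X_j$ agrees with~$A_y$ near~$Z$. This proves the claim.

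\emph{Conclusion.} The sections~$\mu^0$ range over a finite set which does not depend on the shifts. So there are only finitely many possibilities for the complex~$\cK$, its lattices, and the subspaces~$A_y$. We fix $N$, $\eta$, and the~$d_p$ for all of them in advance. We then take the shifts small enough that (P) applies to all the resulting sections $c^{-N}b_z^0$.

For small $\epsilon>0$, let $f'$ be the maximum of the $b_z - \epsilon\eta(z)$ and of the $c^N\mu$ for which $\mu$ is not a vertex of~$\cK$. Then $c^{-N}f'$ is a small perturbation of $f+\rho'$. The monomial indexed by~$z$ can only be active near~$Z$, with or without the correction~$d_p$. By the claim, omitting all the corrections therefore changes neither the active monomials on~$X_j$ nor their slopes along the spaces $\Lambda_y(\cF)$ there.

Let $y \in X_j$, and let $\sigma$ be the set of monomials of~$g$ active at~$y$. When $\epsilon$ is small, only lattice points of $c^N\sigma$ are active at points of~$X_j$ near~$y$. The active ones maximize a linear function minus~$\epsilon\eta$, so they form a simplex of the triangulation. By the definition of~$\Xi_\sigma$, their differences are unimodular on $\Lambda_y(\cF)$. Thus $f'$ is transverse to~$\cF$ along~$X_j$.
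\end{proof}

\begin{rmk}\label{rmk:last-step}
When $j=n+1$, we have $W=X$, and neither (b) nor the corrections are needed. In this case $\rho'$ may be any positive multiple of~$\kappa$, and the shifts may favor any monomials. If $g$ has a single active monomial~$\mu$ near a compact set, then $f'$ is $c^N\mu$ plus a constant there.
\end{rmk}

\begin{proof}[Proof of Theorems~\ref{thm:precise} and~\ref{thm:bertini}]
A generic near copy of~$f$ is transverse to~$\cF$ along~$X_0$. Apply Proposition~\ref{prop:step} for $j=1,\dots,n$, each time taking $\rho'$ to be $\rho$ times the dilation accumulated so far. Each supporting section in its proof has its contact set inside a contact set of the previous polynomial, and inside one of each~$\psi_i$. So (1) and~(2) follow from~(P), if the perturbations are small enough.

For Theorem~\ref{thm:bertini}, take $\cF$ empty and let $f$ be a polynomial of $kL-nmK$ with small contact sets. Then $\psi$ is a transverse section of $c^NkL$. It has more than one monomial and $X$ is connected, so its divisor is nonempty.
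\end{proof}

\section{Embeddings}\label{sec:embeddings}

We now construct a transverse family whose members supply local coordinates everywhere. For a family of polynomials, let $\cA(y)$ be the group of germs at~$y$, modulo constants, generated by the members which are affine near~$y$. It is graded by the line bundles, and its elements of degree zero are integral affine functions. If finitely many germs belong to $\cA(x)$, then they belong to $\cA(y)$ for $y$ near~$x$. By compactness, the conclusions of the next two lemmas therefore survive when the members are replaced by near copies.

Fix coprime integers $c_1, c_2 > 2n$. Choose finitely many compact sets~$R$ covering~$X$, each contained in one of the open sets $R' = R'_x$ of Lemma~\ref{lem:initial}. Choose $r_0>0$ so that $R'$ contains the closed $r_0$-neighborhood of~$R$ in every case. Call a transverse family \defi{adequate} if:
\begin{itemize}
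\item its members are polynomials of positive multiples of~$L$, with contact sets of diameter less than~$r_0$;
\item for each~$x$, the group $\cA(x)$ contains all integral affine functions which are constant along~$\Lambda_x$.
\end{itemize}

\begin{lem}\label{lem:adequate}
There is an adequate family.
\end{lem}

\begin{proof}
Start with the empty family, and do the following for $c=c_1$ and then for $c=c_2$. Apply Theorem~\ref{thm:precise} to a polynomial of $kL-(nm+1)K$ with small contact sets. We get a polynomial~$\psi$, transverse to the current family, of a bundle $k'L - c^NK$. Replace~$\psi$ by transverse raised copies $\psi^{a,b}$, in which $a$ is raised. Here $a$ runs over the monomials of~$\psi$, and $b$ runs over those of~$\kappa$ in a chart chosen for~$a$.

Apply Remark~\ref{rmk:last-step} to each copy in turn, relative to all the other members. We take $\rho' = c^N\kappa$ and let all the shifts for the head~$a$ favor~$b$. This replaces $\psi^{a,b}$ by a polynomial of a positive multiple of~$L$. Up to a constant, it equals a power of~$c$ times $a+c^Nb$ near each point of~$D_a$ where $b$ is active.

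Consequently, if $b$ and~$b'$ are monomials of~$\kappa$ active at~$x$, then $\cA(x)$ contains a power of~$c$ times $b-b'$. This holds for both $c_1$ and~$c_2$, so $\cA(x)$ contains $b-b'$. These differences generate the integral affine functions constant along~$\Lambda_x$.
\end{proof}

\begin{lem}\label{lem:prescribe}
Let $\cF$ be adequate, let $c>2n$, and let $f$ be a polynomial of $kL-nmK$, with $k>0$, whose only active monomial on~$R'$ is~$a$. After passing to near copies, we can enlarge~$\cF$ to an adequate family such that, for some~$N$,
\[
c^N(a+nm\,b) \in \cA(y)
\]
for every $y \in R$ and every monomial~$b$ of~$\kappa$ active at~$y$.
\end{lem}

\begin{proof}
For each $\psi_i \in \cF$ and each of its monomials~$b$ with $D_b \cap R \neq \emptyset$, let $\psi_i^b$ be obtained by adding a small $\delta>0$ to~$b$. We take $\delta$ small enough for~(P), and so that the set $T_b \subset \Omega_b$ where $b+\delta=\psi_i$ lies in~$R'$. Cover $R$ by compact sets $C_x \subset O_x \subset R'$ with $x \in R$, and cover $\bigcup T_b$ in the same way. Here the neighborhoods are standard for~$\cF$ and all the~$\psi_i^b$, and small enough that the second condition for adequacy at~$x$ is witnessed throughout~$O_x$. Let $\psi$ be given by Theorem~\ref{thm:precise} for~$\cF$, $f$, and these sets. The copies~$\psi_i^b$ are not part of the family to which we apply that theorem.

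We check that $\cF$, $\psi$, and the~$\psi_i^b$ nevertheless satisfy the hypothesis of Lemma~\ref{lem:copies}. At a point~$y$, enlarge the set of active monomials of~$\psi_i$ by those~$b$ with $y \in T_b$. If any are added, then $y$ lies in some~$C_x$, and $x \in T_b$ for each added~$b$. So these monomials are not active in~$\psi_i$ at~$x$. By~(P), they and the monomials active at~$x$ are all active at one point whose standard neighborhood contains~$x$. Hence the new differences are unimodular on $\Lambda_x(\cF)$. The old differences, coming from $\cF$ and~$\psi$, are unimodular on~$\Lambda_y$. They are constant along $\Lambda_x(\cF)$, by Theorem~\ref{thm:precise}(2). So the old and new differences are jointly unimodular on~$\Lambda_y$.

We pass to a transverse family by Lemma~\ref{lem:copies}, and then add raised copies of~$\psi$ for all its monomials. The result is adequate, by Theorem~\ref{thm:precise}(1).

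Let $y \in C_x$ with $x \in R$. The copies~$\psi_i^b$ show that $\cA(y)$ contains every monomial of every~$\psi_i$ active at~$x$. By adequacy, it then contains all the integral affine functions constant along $\Lambda_x(\cF)$. It also contains a monomial of~$\psi$ active at~$y$. Along $\Lambda_x(\cF)$, this has the same slope as
\[
c^N\Big(a + nm\,b + n\sum m_ib_i\Big),
\]
where $b$ and~$b_i$ are any monomials of $\kappa$ and~$\psi_i$ active at~$x$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kodaira}]
One direction is Proposition~\ref{prop:converse}. For the other, start with an adequate family. For each~$R$ and each coordinate function~$l$ on the chart containing~$R'$, apply Lemma~\ref{lem:prescribe} to both polynomials from Lemma~\ref{lem:initial}, with $q=nm$. Then $\cA(y)$ contains a power of~$c$ times~$l$, for all $y \in R$. Doing this for $c_1$ and for~$c_2$, we obtain a transverse family such that:
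\begin{itemize}
\item[(A)] For each~$y$, the group $\cA(y)$ contains every germ of an integral affine function.
\end{itemize}
So $X$ has a finite cover by charts, near the closure of each of which certain members are affine and have degree zero combinations giving coordinates. Let $r_1$ be a Lebesgue number for this cover. Use Theorem~\ref{thm:precise} to add a polynomial with contact sets of diameter less than~$r_1/2$, and add its raised copies. The difference between this polynomial and the copy which raises~$b$ is largest on~$D_b$, and is much smaller away from a neighborhood of~$D_b$. Hence:
\begin{itemize}
\item[(B)] Any two points at distance at least~$r_1$ are separated by a degree zero combination of the members.
\end{itemize}
Both properties survive passing to near copies, with the same cover.

Finally, replace each member by $2n+1$ transverse near copies. Write the resulting family as $\psi_1,\dots,\psi_t$, with $\psi_i$ a section of $k_iL$, and let $X'$ be the modification. Define $h \colon X' \to \RR^d$ by the functions $\sum u_iy_i$, where $u$ runs over a basis of the lattice $\{u \in \ZZ^t \mid \sum u_ik_i = 0\}$.

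Given two points $x,x' \in X$, each old member has a copy~$\psi_i$ which is affine near both, since at most $2n$ members fail to be. For these copies, $y_i$ equals $\psi_i$ over both points. By (A) and~(B), the map~$h$ therefore separates points lying over distinct points of~$X$. Also, by~(A), every germ of an integral affine function on~$X$ is pulled back by~$h$. For any~$i$, choose a copy~$\psi_{i'}$ of the same old member which is affine near~$x$. Then $y_i - y_{i'}$ is pulled back by~$h$, and it differs from~$y_i$ by an affine section on~$X$. It follows that $h$ is injective on the fibers of $X' \to X$, that it is proper, and that every germ of an integral affine function on~$X'$ is pulled back. So $h$ is an embedding.
\end{proof}

\section{Algebraic realizations of tropical manifolds}\label{sec:realizations}

In this section, $V$ is a smooth projective variety over a complete discretely valued field, with value group~$\ZZ$. An \defi{arrangement complement} is the complement of an essential hyperplane arrangement in projective space, embedded in a torus by its linear forms.

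\begin{defn}\label{def:atlas}
A \defi{linear atlas} for~$V$ over~$X$ is a continuous map $\tau \colon V^\an \to X$ with the following property. The manifold~$X$ is covered by open sets~$O$, each identified with an open subset of the tropicalization of an arrangement complement~$H$, such that $\tau^{-1}(O)$ is isomorphic over~$O$ to $\val^{-1}(O) \subset H^\an$.

A line bundle~$\cL$ on~$V$ has \defi{tropicalization}~$L$ if it is trivial over the sets $\tau^{-1}(O)$, with transition functions~$u$ whose logarithms $\log\lvert u\rvert$ are the pullbacks of the transition functions of~$L$.
\end{defn}

Assume that $\cL$ is ample and $L$ is positive. We take the cover~$\cU$ to refine the atlas. Call a monomial~$b$ rational if its constant term is rational in these charts. After a finite extension, a rational monomial on a small chart has the form $b\circ\tau = \log\lvert u_b\rvert$, where $u_b$ is a nowhere vanishing section over that chart: take a Laurent monomial in the linear forms of~$H$. Transversality, (A), and (B) are open conditions, so we may assume that all our monomials are rational.

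A \defi{lift} of a polynomial~$\psi$ of~$kL$ is a section $S \in H^0(V,\cL^k)$ such that, over each $x \in X$,
\begin{equation}\label{eq:lift}
\log\Big\lvert S - \sum_{b \text{ active at } x} u_b\Big\rvert < \psi(x).
\end{equation}
If $\psi$ is transverse, then we can apply Proposition~\ref{prop:kmw} to the complex of its active sets, with $\Xi_\sigma = \ZZ^\sigma$. This gives a polynomial with monomials $\sum z_\mu\mu - \epsilon\eta(z)$, which we call a \defi{$c^N$-refinement} of~$\psi$. For small~$\epsilon$, refining members of a transverse family preserves transversality.

\begin{lem}\label{lem:lift}
For large~$N$, a $c^N$-refinement of~$\psi$ with small~$\epsilon$, or any rational near copy of it, has a lift over a finite extension.
\end{lem}

\begin{proof}
We use the Serre vanishing argument for semipositive metrics, as in~\cite{zhang}. For each active set~$\sigma$ of~$\psi$, the union of the $D_\mu$, for $\mu \in \sigma$, lies in the interior of $\bigcap_{\mu \in \sigma}\Omega_\mu$, by Definition~\ref{def:polynomial}. Choose a compact rational polyhedral neighborhood $Y_\sigma$ of this union inside that intersection. Choose a compact rational polyhedral set~$Y'_\sigma$ which is disjoint from the union and contains the complement of the interior of~$Y_\sigma$. There is a rational $\gamma>0$ such that $\mu \leq \psi - 4\gamma$ on $Y_\sigma \cap Y'_\sigma$, for all $\mu \in \sigma$.

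The section $\psi\circ\tau$ defines a piecewise linear metric on~$\cL^k$, which is locally the maximum of the $\log\lvert u_\mu\rvert$. Such a maximum is semipositive, and a semipositive piecewise linear metric on a proper variety comes from a nef model~\cite[Secs.~2--3]{gm}. By~\cite[Lem.~4.4]{bl}, after an admissible blow-up, any finite set of compact strictly analytic domains are generic fibers of open formal subschemes. We apply this to all the $\tau^{-1}(Y_\sigma)$ and $\tau^{-1}(Y'_\sigma)$. We get a normal projective model~$\mathcal V$ which carries the nef model and also an ample $\QQ$-model of~$\cL$. A convex combination of the two, shifted by a constant, is an ample $\QQ$-model whose metric~$\psi^*$ is within $\gamma/2$ of $\psi\circ\tau - 2\gamma$. By Serre vanishing, for all large~$e$ there is a model $\cL_e$ of~$\cL^{ke}$ with $H^1(\mathcal V,\cL_e)=0$, whose metric is within a bounded distance of~$e\psi^*$.

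Take $e=c^N$, and let $b$ be a monomial of the refinement, with support~$\sigma$. Over $Y_\sigma \cap Y'_\sigma$, we have $\log\lvert u_b\rvert \leq e(\psi-4\gamma)+1$. Up to a scalar of bounded valuation, $u_b$ is defined over a fixed field, and it is a section of the formal completion of~$\cL_e$ on the overlap of the two open sets. By formal GAGA, this \v Cech cocycle is a coboundary. We obtain a global section~$S_b$ with
\[
\log\lvert S_b-u_b\rvert \leq e(\psi-\gamma) \text{ over } Y_\sigma,
\qquad
\log\lvert S_b\rvert \leq e(\psi-\gamma) \text{ over } Y'_\sigma.
\]
The refinement is larger than $e(\psi-\gamma)$ everywhere, and $b$ is active only inside~$Y_\sigma$. So $S=\sum S_b$ is a lift.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Take a transverse family satisfying (A) and~(B). Replace each member by two transverse near copies. Then take a $c_1^N$-refinement of the first and a $c_2^N$-refinement of the second, with $N$ large. Properties (A) and~(B) persist, the first because $c_1$ and~$c_2$ are coprime. Passing to $2n+1$ near copies of each member gives a family $\psi_1,\dots,\psi_t$ and an embedding $h \colon X' \to \RR^d$, as in Section~\ref{sec:embeddings}. By Lemma~\ref{lem:lift}, the $\psi_i$ have lifts~$S_i$.

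Let $U \subset V$ be the locus where no $S_i$ vanishes. By~\eqref{eq:lift}, the formula
\[
\pi(\xi) = \big(\tau(\xi), \log\lvert S_1(\xi)\rvert, \dots, \log\lvert S_t(\xi)\rvert\big)
\]
defines a proper map $\pi \colon U^\an \to X'$. The degree zero Laurent monomials $\prod S_i^{u_i}$ define $\iota \colon U \to \Gm^d$, whose coordinatewise logarithm is $h\circ\pi$.

To study~$\iota$, extend scalars to a complete algebraically closed field with value group~$\RR$. The fiber $\tau^{-1}(x)$ is a strictly affinoid space. Its reduction~$H_x$ is an initial degeneration of~$H$, so it is an arrangement complement, whose Bergman fan is the local model of~$X$ at~$x$. The units of~$H_x$ modulo constants are the integral slopes at~$x$, and the torus with cocharacter space~$\Lambda_x$ acts freely on~$H_x$. Let $b_{i0},\dots,b_{ir_i}$ be the monomials of~$\psi_i$ active at~$x$. By transversality, the reductions~$t_{ij}$ of $u_{b_{ij}}/u_{b_{i0}}$ are the coordinates on the torus factors in a decomposition
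\[
H_x = \Gm^{r_1}\times\dots\times\Gm^{r_t}\times H',
\]
where $H'$ is an arrangement complement. By~\eqref{eq:lift}, the function $z_i = S_i/u_{b_{i0}}$ has reduction $\bar z_i = 1+t_{i1}+\dots+t_{ir_i}$.

The fiber of~$\pi$ over $(x,y_1,\dots,y_t)$ is the subdomain where $\lvert z_i\rvert = \lvert\lambda_i\rvert$, for scalars with $\log\lvert\lambda_i\rvert = y_i-\psi_i(x)$. Adjoining the $\zeta_i=z_i/\lambda_i$ and their inverses gives a flat model of it, since the nonconstant~$\bar z_i$ are part of a coordinate system. In the special fiber, the factor $\Gm^{r_i}$ is replaced by $\{\bar z_i\neq0\}$ if $\lvert\lambda_i\rvert=1$, and by $\{\bar z_i=0\}\times\Gm$ otherwise. This special fiber is again a nonempty arrangement complement. Its coordinate ring is generated by its units, and these are generated by the units of~$H_x$ and the~$\bar\zeta_i$. By~(A), and using the ratios $S_i/S_{i'}$ as in Section~\ref{sec:embeddings}, all of them are reductions of scalar multiples of Laurent monomials in the coordinates of~$\iota$.

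It follows that $\iota$ restricts to a closed immersion from each fiber of~$\pi$ into the corresponding fiber of the tropicalization map of~$\Gm^d$. Since $h$ is injective and $h\circ\pi$ is proper, $\iota$ is a closed embedding. Its tropicalization is $h(X')$, up to sign. Its initial degenerations are the arrangement complements above, which are reduced and irreducible, so all the weights are one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:drinfeld}]
The quotient~$V$ is smooth and projective, with ample canonical bundle~\cite{mustafin,kurihara}. Drinfeld's space maps to the building by sending a point to the induced norm on linear forms, and $\Gamma$ acts freely on the building.

Fix a vertex, that is, a lattice of linear forms, and choose forms~$\ell_i$ lifting all the points of the projective space over the residue field. Put $w_i=-\log\lvert\ell_i\rvert$. If $\max w_i-\min w_i<1$, then every primitive form in the lattice has the same absolute value as one of the~$\ell_i$. So the preimage of the open star of the vertex is the subset of the complement of the hyperplanes $\ell_i=0$ defined by this inequality. The star itself is a neighborhood of the origin in the Bergman fan of the finite projective space. Every $\log\lvert\ell/\ell'\rvert$ is affine on it. Thus the quotient~$X$ of the building is a closed tropical manifold, and $V$ has a linear atlas over it.

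For a basis $B=(\ell_0,\dots,\ell_n)$ of the space of linear forms, let $\omega_B=\bigwedge_{i \geq 1} d\log(\ell_i/\ell_0)$. These forms trivialize the canonical bundle. Their ratios are constants times ratios of products of linear forms, so the canonical bundle has a tropicalization~$L$. The invariant function $\max_B\log\lvert\omega_B\rvert$ is a section of~$L$. By the ultrametric Hadamard inequality, the maximum is attained at the orthogonal bases for the norm. Over the star of our vertex, one of these is a basis of the lattice consisting of forms~$\ell_i$. Hence the section is $\kappa$ plus an affine function there, and we identify it with~$\kappa$.

Every interval in the lattice of subspaces of a finite projective space defines a connected matroid. So the strata of~$X$ are the open simplices of the building. For a point~$y$ in an open simplex~$\Delta$, the average~$b$ of the monomials of~$\kappa$ active at~$y$ therefore satisfies $\kappa-b\geq\gamma\operatorname{dist}(\,\cdot\,,\overline\Delta)$ on a ball about~$y$. Both $\gamma>0$ and the radius can be chosen independently of~$y$. Let $q$ be the sum of the squares of the barycentric coordinates. It is Lipschitz, and strictly convex on each simplex. Extend its tangent on~$\Delta$ at~$y$ to an affine function~$l$ of bounded slope. If $x'$ is a point of~$\overline\Delta$ nearest to~$x$, then
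\[
(\kappa+\epsilon q-b-\epsilon l)(x)\geq(\gamma-C\epsilon)\operatorname{dist}(x,x')+\epsilon\,(q-l)(x').
\]
For small~$\epsilon$, this is positive unless $x=y$. So $\kappa+\epsilon q$ shows that $L$ is positive, and Theorem~\ref{thm:realization} applies.
\end{proof}

\end{document}
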